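\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[colorlinks,citecolor=magenta,urlcolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Defn}[1]{\emph{#1}}
\newcommand{\hchi}{\widehat{\chi}}

\title{A quadratic exponent for the number of even-dimensional neighborly polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Neighborly polytope, number of polytopes, oriented matroid, lexicographic lifting}
\subjclass[2020]{Primary 52B05; Secondary 52B11, 52C40}

\begin{document}

\begin{abstract}
We prove that for even $d$ there are $(n!)^{\Theta(d^2)}$ labeled neighborly $d$-polytopes with $n$ vertices. The best previous lower bound, given by Gale sewing, had exponent $d/2$. The same construction produces $2^{n^{\Omega(d)}}$ neighborly oriented matroids, and shows that almost none of them is realizable when $d\ge 10$.
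\end{abstract}

\maketitle

\section{Introduction}

A $d$-polytope is \Defn{neighborly} if any $\lfloor d/2\rfloor$ of its vertices form a face. Simplicial neighborly polytopes are the extremal objects of the Upper Bound Theorem, and for four decades they have also supplied the main lower bounds for the number of polytopes. Throughout, $d$ is fixed, $n$ tends to infinity, and we count combinatorial types with labeled vertices. The following bounds are known.

\begin{thm}[Goodman--Pollack \cite{GP}, Alon \cite{Alon}, Padrol \cite{Padrol}]\label{thm:known}
Among the $d$-polytopes with $n$ vertices,
\begin{compactenum}[\bf(i)]
\item there are at most $(n!)^{d^2+o(1)}$ combinatorial types, and
\item at least $(n!)^{\lfloor d/2\rfloor-o(1)}$ of these types are neighborly.
\end{compactenum}
\end{thm}

The first factorial lower bound, with exponent $1/2$, came from Shemer's sewing construction \cite{Shemer}. Padrol obtained part (ii) by Gale sewing, which Gonska and Padrol \cite{GonskaPadrol} later described in terms of lexicographic liftings. Padrol, Philippe and Santos \cite{PPS} raised the exponent to $d-2$ for general polytopes. Their polytopes are neighborly when $d$ is odd. For even $d$, they point out that their family contains no more neighborly polytopes than Padrol's.

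The even case is the constrained one. There, a polytope is neighborly only if each of its minimal Radon partitions has two parts of equal size, so that reversing the orientation of a single $(d+1)$-tuple of vertices always destroys neighborliness. Adiprasito and Padrol \cite{AP} used a construction of Kortenkamp \cite{Kortenkamp} to show that these polytopes are nevertheless universal when the dimension is allowed to grow with $n$. They also showed that sewing and Gale sewing, the standard sources of examples in fixed dimension, yield only contractible realization spaces. Both procedures are sequences of lexicographic steps. A sewing step is specified by a flag of faces, and a Gale sewing step by a signed ordering of the vertices, so together they produce at most $(n!)^{O(d)}$ types.

We show that the true exponent is quadratic in $d$.

\begin{thm}\label{thm:main}
Let $d\ge 10$ be even and put $t=\lfloor (d-2)/4\rfloor$. The number of neighborly $d$-polytopes with $n$ labeled vertices is at least
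\[(n!)^{\frac d2+\frac{t(t-3)}{2}-o(1)}.\]
\end{thm}

This improves Theorem~\ref{thm:known}(ii) for every even $d\ge 18$. The exponent is $d^2/32-O(d)$, which matches Theorem~\ref{thm:known}(i) up to an absolute constant factor. In particular, in large even dimension almost no neighborly polytope is sewn or Gale sewn.

Without the requirement of realizability, the construction gives far more. Padrol \cite{Padrol} found factorially many non-realizable neighborly oriented matroids, whereas the number of neighborly spheres is known to grow faster than any power of $n!$ \cite{NZ}. It turns out that oriented matroids behave like spheres in this respect.

\begin{thm}\label{thm:om}
Let $d$ and $t$ be as in Theorem~\ref{thm:main}. There are $2^{\Omega(n^t)}$ neighborly uniform oriented matroids of rank $d+1$ on $n$ elements. Hence the proportion of realizable ones tends to zero.
\end{thm}

Both results come from a way of changing many orientations at once. We start with $t+1$ convex curves and $t$ fixed points, placed so that all orientations are prescribed except those of the tuples using one point from each curve and all the fixed points. We then lift twice for each curve, in two opposite orders. After this, the undetermined orientations enter every Radon partition in pairs that cancel, so the result is neighborly whatever they are. With $m$ points on each of $t$ curves, they locate the points of the last curve with precision $m^{-t}$ in about $t$ directions. Letting points record their cells in an arrangement of spanned hyperplanes is the idea behind the lower bound of Goodman and Pollack for order types \cite{GP}; what is new here is that it can be done without losing neighborliness.

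We do not determine the optimal constant in front of $d^2$, and we do not settle the conjecture of \cite{AP} that neighborly $4$-polytopes are universal. Our construction spends four dimensions on each curve, and we expect that in the smallest dimension there is no room for anything comparable.

\begin{conj}
The number of neighborly $4$-polytopes with $n$ labeled vertices is $(n!)^{2+o(1)}$.
\end{conj}

\section{Counting neighborly polytopes of even dimension}

We refer to \cite{BLSWZ} for oriented matroids. All chirotopes are uniform. When the ground set is linearly ordered, we write $\chi(T)$ for the value of a rank $r$ chirotope $\chi$ on the $r$-set $T$, listed increasingly. The circuit supported on $S=\{s_1<\dots<s_{r+1}\}$ has the signs
\[C_S(s_i)=(-1)^i\chi(S\setminus s_i).\]
We call $\chi$ \Defn{balanced} if each circuit has equally many positive and negative elements. For even $d$, the balanced chirotopes of rank $d+1$ are those of the neighborly oriented matroids, and the realizable ones among them are those of the neighborly $d$-polytopes \cite{Sturmfels}. These polytopes are \Defn{rigid}: the labeled face lattice determines the chirotope up to sign \cite[Theorem~2.10]{Shemer}, \cite[Theorem~4.2]{Sturmfels}. It is therefore enough to count balanced chirotopes.

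We need a relaxation of this notion. Let $r$ be odd, and let the ground set be partitioned into linearly ordered \Defn{blocks}. Listing the blocks one after another gives a linear order on the ground set. For a set $S$, let $L(S)$ consist of the last elements of those intersections $S\cap B$, with $B$ a block, that have odd cardinality. We say that $\chi$ is \Defn{balanced by blocks} if
\begin{compactenum}[(B1)]
\item $\chi(T)$ depends only on the cardinalities of the sets $T\cap B$ and on their first elements, and
\item $\sum_{l\in L(S)}C_S(l)=0$ for every set $S$ of $r+1$ elements.
\end{compactenum}
Neither condition depends on the order in which the blocks are listed. If all blocks are singletons, the conditions say that $\chi$ is balanced. Write $L(S)=\{l_1<l_2<\cdots\}$. This set has even cardinality, and the position of $l_j$ in $S$ has the parity of $j$. So (B2) asks for the vanishing of
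\[\delta\chi(S):=\sum_j(-1)^j\chi(S\setminus l_j).\]

Our basic operation dissolves one block at the cost of two dimensions. When that block is a singleton, it is a Gale sewing step in the form used in \cite{GonskaPadrol}.

\begin{lem}\label{lem:lift}
Let $\chi$ be a chirotope of odd rank $r$, on at least $r+3$ elements, that is balanced by blocks. List the blocks in any order, and let $A$ be the last one. For a set $T$, let $T^\circ$ be obtained by deleting the first and the last element of $T\cap A$ if $|T\cap A|\ge2$, and the last two elements of $T$ otherwise. Then
\[\hchi(T):=\chi(T^\circ),\qquad |T|=r+2,\]
is a chirotope, which is realizable if $\chi$ is. It is balanced by blocks for the partition in which $A$ is split into singletons.
\end{lem}

\begin{proof}
Given a chirotope $\psi$ of rank $\rho$ and a linear order $\prec$ on its ground set, the \Defn{lexicographic lifting} of $\psi$ is the chirotope of rank $\rho+1$ with value $\psi(e_1,\dots,e_\rho)$ on $(e_1,\dots,e_{\rho+1})$ whenever $e_{\rho+1}$ is the $\prec$-largest entry. This operation is dual to a lexicographic extension \cite[Section~7.2]{BLSWZ}, with the new element removed. A realization of $\psi$ is lifted by appending a positive coordinate that grows rapidly along $\prec$.

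Reorient $\chi$ on $A$, and lift it along the order obtained from $<$ by reversing $A$. Consider an $(r+1)$-set $T$ with $c\ge1$ elements in $A$. Moving $\min(T\cap A)$ to the end contributes the sign $(-1)^{c-1}$, and so does the reorientation. Hence the lifted chirotope takes the value $\chi(T\setminus\min(T\cap A))$ on $T$. If $c=0$, it takes the value $\chi(T\setminus\max T)$. A second lifting, along $<$, gives $\hchi$.

Condition (B1) is inherited, since from blocks other than $A$ only final segments are deleted. For (B2), let $|S|=r+3$ and $S\cap A=\{a_1<\dots<a_c\}$. We show that $\delta\hchi(S)=\delta\chi(S^\circ)$, which vanishes.

Suppose that $c\ge2$. For $l\in L(S)\setminus A$ we have $(S\setminus l)^\circ=S^\circ\setminus l$, so the blocks other than $A$ contribute the same terms to both sums. The remaining terms of $\delta\hchi(S)$ are $\hchi(S\setminus a_1),\dots,\hchi(S\setminus a_c)$, with alternating signs. The first two are equal and cancel. By (B1), the other $c-2$ all equal $\chi(S^\circ\setminus a_{c-1})$. They cancel if $c$ is even, and if $c$ is odd they leave exactly the contribution of $A$ to $\delta\chi(S^\circ)$.

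Suppose that $c\le1$, and let $w<y<x$ be the last three elements of $S$, so that $S^\circ=S\setminus\{x,y\}$. The sets $L(S)$ and $L(S^\circ)$ have the same elements below $w$, and these contribute the same terms to both sums. Every further term of either sum is $\pm\chi(S^\circ\setminus w)$, with alternating signs. Both sums have an even number of terms, so the numbers of further terms have the same parity, and the two sums agree.
\end{proof}

We call $\hchi$ the \Defn{lift of $\chi$ along $A$}. Let $g<g'$ be the first and last elements of $A$ if $|A|\ge2$, and the last two elements of the ground set otherwise. For $e_1,\dots,e_r\notin\{g,g'\}$, the definition gives
\begin{equation}\label{eq:contract}
\hchi(e_1,\dots,e_r,g,g')=(-1)^{|\{i\,:\,e_i\in A\}|}\,\chi(e_1,\dots,e_r).
\end{equation}
Thus $\hchi$ determines $\chi$ away from $g$ and $g'$, no matter how the other blocks were listed.

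\medskip

The next task is to find many chirotopes that are balanced by blocks. Fix $t\ge2$ and put $r=2t+1$. Choose an ordered list of vectors in $\R^r$ whose maximal minors are all positive, except that the minor of the last $r$ vectors is zero. For instance, take the vectors $(h_j,1,j,\dots,j^{r-2})$, where $h_j$ is zero for the last $r$ indices and is positive and rapidly decreasing before that. Name the members of the list, in order,
\[
w_1,f_{1,2},\dots,f_{1,r-1},\ \ \dots,\ \ w_t,f_{t,2},\dots,f_{t,r-1},\quad
f_{0,r-1},\dots,f_{0,1},\quad
\underbrace{f_{0,0},\,u_1,f_{1,0},\,\dots,\,u_t,f_{t,0}}_{\text{last $r$ vectors}}.
\]
For a small $\eta>0$, set
\[f_{i,1}:=u_i-\eta w_i\qquad(1\le i\le t).\]
Given integers $0\le c_0,\dots,c_t\le r$ and a set $M\subseteq\{1,\dots,t\}$, let $F(c,M)$ be the family with blocks $(f_{i,0},\dots,f_{i,c_i-1})$ for $0\le i\le t$, and $(u_i)$ for $i\in M$. The \Defn{type} $(c,M)$ is \Defn{transversal} if all $c_i$ equal $1$ and $M=\{1,\dots,t\}$.

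\begin{lem}\label{lem:flags}
The following holds if $\eta$ is small enough.
\begin{compactenum}[\bf(i)]
\item If $F=F(c,M)$ has $r$ members and its type is not transversal, then it is a basis.
\item If $F=F(c,M)$ has $r+1$ members and $L(F)\ne\varnothing$, then its linear dependence is unique up to scaling, and has equally many positive and negative coefficients on $L(F)$.
\end{compactenum}
\end{lem}

\begin{proof}
Let $J=\{i\ge1:c_i\ge2\}$. The members of $F\setminus L(F)$ come in pairs $\{f_{i,2k},f_{i,2k+1}\}$. Order each pair as in the list, with $f_{i,1}$ taking the place of $u_i$ when $i\ge1$, and let $\Omega$ be the wedge product of all the pairs. At $\eta=0$, each pair consists of two adjacent members of the list.

For $i\in J$ we have $u_i\equiv\eta w_i$ modulo the span of the pairs. We may therefore replace $u_i$ by $w_i$ in $L(F)$ for $i\in J\cap M$, without changing the signs in question. Let $v_1,\dots,v_p$ be the resulting vectors. They are distinct members of the list, and none of them occurs in a pair at $\eta=0$. Number them in the order of the list.

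In case (i), consider the determinant $\Omega\wedge v_1\wedge\dots\wedge v_p$. In case (ii), consider the $p$ determinants obtained by omitting one $v_j$. We claim that all of these are positive for small $\eta$. This proves (i). It also proves (ii), because then $p$ is even and the coefficients of $v_1,\dots,v_p$ alternate in sign by Cramer's rule.

At $\eta=0$, each of these determinants is a maximal minor of the list, since sorting adjacent pairs into place is an even permutation. So it is positive unless it is the last minor. In that case the determinant equals
\[\det(f_{0,0},u_1',f_{1,0},\dots,u_t',f_{t,0}),\qquad u_i'=\begin{cases}u_i-\eta w_i&\text{if }i\in J,\\ u_i&\text{otherwise.}\end{cases}\]
Here $J\neq\varnothing$. Indeed, otherwise the determinant would have transversal type. This is excluded in (i). It cannot occur in (ii), where the omitted vector would then belong to a block of size two. Moving $w_i$ from position $2i$ to the front is an odd permutation. Hence the coefficient of $\eta$ in the displayed determinant is a sum of $|J|$ positive minors of the list, and the claim follows.
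\end{proof}

Fix such an $\eta$. We now turn each flag into a curve by iterated integration, as in the theory of Chebyshev systems \cite{KS}. Given $\ep>0$ and piecewise constant \Defn{weights} $\omega_{i,1},\dots,\omega_{i,r-1}\colon[-1,1]\to[\frac12,2]$, define
\[
a_i^{[r-1]}(\theta)=f_{i,r-1},\qquad
a_i^{[k]}(\theta)=f_{i,k}+\ep\int_0^\theta\omega_{i,k+1}(\sigma)\,a_i^{[k+1]}(\sigma)\,d\sigma,\qquad a_i:=a_i^{[0]}.
\]
Let $A_i$ be a finite set of points on the curve $a_i$, ordered by their parameters. We consider the configuration with blocks $A_0,\dots,A_t,\{u_1\},\dots,\{u_t\}$. The \Defn{type} $(c,M)$ of a subset records how many points it takes from each $A_i$, and which $u_i$ it contains.

\begin{lem}\label{lem:curves}
There is an $\ep>0$, independent of the weights and of the sets $A_i$, such that the determinant of every $r$-subset of non-transversal type $(c,M)$ has the same sign as that of $F(c,M)$. Any chirotope that has these signs on the non-transversal subsets is balanced by blocks.
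\end{lem}

\begin{proof}
We drop the index $i$. Let $\theta_1<\dots<\theta_c$ and $k+c\le r$. Subtracting each factor from the next one gives
\[
\bigwedge_{j=1}^c a^{[k]}(\theta_j)=\ep^{c-1}\,a^{[k]}(\theta_1)\wedge\int_{\theta_1}^{\theta_2}\!\!\cdots\!\int_{\theta_{c-1}}^{\theta_c}\ \bigwedge_{j=1}^{c-1}\omega_{k+1}(\sigma_j)\,a^{[k+1]}(\sigma_j)\ d\sigma.
\]
By iteration, $a(\theta_1)\wedge\dots\wedge a(\theta_c)$ is a positive multiple of an average of products $a^{[0]}(\cdot)\wedge\dots\wedge a^{[c-1]}(\cdot)$. Since $a^{[k]}=f_k+O(\ep)$ uniformly, this average is $f_0\wedge\dots\wedge f_{c-1}+O(\ep)$. There are finitely many types, so the first statement follows from Lemma~\ref{lem:flags}(i).

Condition (B1) holds because a non-transversal sign depends only on the type, and a transversal set is determined by its first elements. If $|S|=r+1$ and $l\in L(S)$, then $S\setminus l$ is not transversal. So the signs $C_S(l)$ agree, up to a common factor, with those in Lemma~\ref{lem:flags}(ii). This gives (B2).
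\end{proof}

Fix such an $\ep$, and let all weights of the curves $a_1,\dots,a_t$ be $1$. The transversal signs are governed by the linear functionals
\[\varphi_x(p)=\det\bigl(p,u_1,a_1(x_1),\dots,u_t,a_t(x_t)\bigr),\qquad x\in[-1,1]^t,\]
on the $(t+1)$-dimensional space $V=\R^r/\langle u_1,\dots,u_t\rangle$. We give $V$ a Euclidean norm and write $z=f_{0,0}$. Then $\varphi_0(z)=0$, and the partial derivative $\partial_i\varphi_0$ is obtained from $\varphi_0$ by substituting $-\ep\eta w_i$ for $f_{i,0}$. As only the last minor of the list vanishes, we find that
\begin{equation}\label{eq:nondeg}
\varphi_0(f_{0,1})\ne0,\qquad \partial_i\varphi_0(z)\neq0,\qquad \varphi_0(f_{j,0})=0,\qquad \partial_i\varphi_0(f_{j,0})\ne0\iff i=j,
\end{equation}
for $1\le i,j\le t$. In particular, $\varphi_0,\partial_1\varphi_0,\dots,\partial_t\varphi_0$ form a basis of $V^*$.

\begin{lem}\label{lem:separate}
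There are a neighborhood $U$ of $z$ in $V$ and a constant $K$ with the following property. For every integer $m\ge K$ there are sets $X_1,\dots,X_t\subset(-1,1)$, of cardinality between $m$ and $Km$, such that any $p,p'\in U$ with $\|p\wedge p'\|\ge Km^{-t}$ satisfy $\varphi_x(p)\,\varphi_x(p')<0$ for some $x\in X_1\times\dots\times X_t$.
\end{lem}

\begin{proof}
By \eqref{eq:nondeg}, there are a cube $Q\subset(-1,1)^t$ around $0$, a ball $U$ around $z$ and a constant $C\ge1$ such that $1/C\le|\partial_i\varphi_x(p)|\le C$ for all $x\in Q$, $p\in U$ and all $i$. The map sending $x$ to the line spanned by $\varphi_x$ is a local diffeomorphism at $0$ into the projective space of $V^*$. Hence there are interior points $x^1,\dots,x^t$ of $Q$ such that $\varphi_{x^1},\dots,\varphi_{x^t}$ form a basis of the annihilator of $z$. Put $X_1=(-1,1)\cap\frac1m\Z$ and
\[X_i=\{x^j_i+km^{-i}\ :\ 1\le j\le t,\ k\in\Z,\ |k|\le C^2m+1\}\qquad(2\le i\le t).\]

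Let $q\in U$ and fix $j$. Starting from $x=x^j$, move the first coordinate to a point of $X_1$ with $|\varphi_x(q)|\le C/m$. Then treat the coordinates $i=2,\dots,t$ in turn. If $|\varphi_x(q)|\le Cm^{-(i-1)}$, then $\varphi_x(q)$ has a zero in the variable $x_i$ within distance $C^2m^{-(i-1)}$ of $x_i^j$. So some value in $X_i$ achieves $|\varphi_x(q)|\le Cm^{-i}$. The total displacement is $O(\|q-z\|+1/m)$, and we stay in $Q$ once $U$ is small and $m$ is large. We obtain functionals $\psi_1,\dots,\psi_t$ of the form $\varphi_x$, with $x\in X_1\times\dots\times X_t$, such that $|\psi_j(q)|\le Cm^{-t}$ and $\psi_j$ is as close to $\varphi_{x^j}$ as we wish. After shrinking $U$ again, there is thus a constant $\gamma>0$ with $\max_j|\psi_j(\xi)|\ge\gamma\|\xi\|$ for all $\xi$ orthogonal to $q$.

Apply this to $q=(p+p')/2$. Write $(p-p')/2=\alpha q+\xi$ with $\xi$ orthogonal to $q$; we have $|\alpha|\le1$ if $U$ is small. Then $\|p\wedge p'\|=2\|q\|\|\xi\|$, so for large $K$ some $j$ satisfies $|\psi_j(\xi)|>2Cm^{-t}$. For this $j$, the numbers
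\[\psi_j(p)=(1+\alpha)\psi_j(q)+\psi_j(\xi)\qquad\text{and}\qquad\psi_j(p')=(1-\alpha)\psi_j(q)-\psi_j(\xi)\]
have opposite signs.
\end{proof}

It remains to choose the points on $a_0$ and to keep track of what the lifts remember.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Write $d=4t+2+2s$ with $s\in\{0,1\}$, and let $m=\lfloor n/\log n\rfloor$. For $1\le i\le t$, let $A_i$ consist of the points of $a_i$ with parameters in $X_i\cup\{-1,1\}$. If $s=1$, add to $A_1$ two further points with parameters in $(-1,1)$, and call this pair $G_{t+1}$. Let $A_0$ consist of $a_0(-1)$, $a_0(1)$ and the $N$ \Defn{probes} $a_0(h),a_0(2h),\dots,a_0(Nh)$, where $h=\theta_*/N$ and $\theta_*>0$ is a small constant. We choose $N$ so that there are $n$ elements in total, including $u_1,\dots,u_t$. Thus $N=n-O(n/\log n)$. For $0\le i\le t$, let $G_i=\{a_i(-1),a_i(1)\}$.

\smallskip
\emph{Choosing the weights.} Outside $(0,\theta_*]$, the weights of $a_0$ are $1$. On each interval $((j-1)h,jh]$ we let $\omega_{0,k}=\rho_k/\rho_{k-1}$ be constant, where $\rho_k=1$ for $k=0$ and for $k\ge t$, and
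\[\rho_k\in[1,2]\cap\bigl(1+K'N^km^{-t}\,\Z\bigr)\qquad(1\le k\le t-1).\]
Here $K'$ is a large constant, and the $\rho_k$ are chosen independently for each $j$. The number of choices on one interval is at least
\begin{equation}\label{eq:choices}
\prod_{k=1}^{t-1}\frac{m^t}{K'N^k}\ \ge\ \frac{n^{t(t-1)/2}}{(\log n)^{O(1)}}.
\end{equation}
On such an interval, Taylor's formula reads
\[a_0(jh)=\sum_{k=0}^{r-1}\rho_k\,\frac{(\ep h)^k}{k!}\,a_0^{[k]}\bigl((j-1)h\bigr).\]

Take two different systems of weights, and let $j$ be the first interval on which they differ. Let $p$ and $p'$ be the two resulting positions of the $j$th probe. The vectors $a_0^{[k]}((j-1)h)$ are the same for both systems. Hence $p-p'$ is a linear combination of those with $1\le k\le t-1$, and one of the coefficients has absolute value at least $K'm^{-t}\min_{k<t}(\ep\theta_*)^k/k!$.

The images of $z,f_{0,1},\dots,f_{0,t}$ in $V$ are linearly independent, because together with $u_1,\dots,u_t$ these vectors give a nonzero minor of the list. If $\theta_*$ is small, then $p$ and $p'$ lie in $U$, and $p'$ and the vectors $a_0^{[k]}((j-1)h)$ are as close to $z$ and $f_{0,k}$ as we wish, whatever the weights. So for large $K'$ we have
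\[\|p\wedge p'\|=\|(p-p')\wedge p'\|\ge Km^{-t}.\]
By Lemma~\ref{lem:separate}, some transversal determinant has strictly opposite signs for the two systems, and it involves no element of any $G_i$.

Perturb each configuration slightly into general position, keeping all nonzero signs. By Lemma~\ref{lem:curves}, we get a realizable chirotope $\chi_{-1}$ that is balanced by blocks. The labels of the elements that are not probes are fixed once and for all, while the remaining labels are assigned to the probes in any of the $N!$ possible ways. The restriction of $\chi_{-1}$ to the complement of the sets $G_i$ determines this assignment. Indeed, the sign of a tuple consisting of two probes and $r-2$ fixed other elements tells which probe comes first. By the previous paragraph, this restriction also determines the weights.

\smallskip
\emph{Lifting.} Let $\chi_0$ be the lift of $\chi_{-1}$ along $A_0$, for a fixed listing of the other blocks. From now on the probes are singleton blocks. For $1\le i\le t$, let $\chi_i$ be the lift of $\chi_{i-1}$ along $A_i$, with the following listing: first the other blocks that are not probes, in a fixed order, then the probes in an arbitrary order $\pi_i$, and finally $A_i$. If $s=1$, lift once more in the same way, with the two elements of $G_{t+1}$ listed last. By Lemma~\ref{lem:lift}, the final chirotope $\chi_{t+s}$ is realizable and balanced, of rank
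\[r+2(t+1)+2s=d+1.\]

By \eqref{eq:contract}, $\chi_{t+s}$ determines each $\chi_i$ on the complement of $\bigcup_{j>i}G_j$. In particular it determines the labeling of the probes and the weights.

It also determines each $\pi_i$ up to cyclic rotation. To see this, take a set $B_0$ of $2t+2$ elements in a block $A_{i'}$ with $i'\notin\{0,i\}$, avoiding all the sets $G_j$, and put $B=B_0\cup G_1\cup\dots\cup G_{i-1}$. For a probe $p$, the sign $\chi_0(B_0,p)$ is the value of $\chi_{-1}$ on $B_0$ with its last element removed. It therefore depends neither on $p$ nor on any of our choices. By \eqref{eq:contract}, the same holds for $\chi_{i-1}(B,p)$. If $p,p',p''$ are probes that are increasing in $\pi_i$, then
\[\chi_i(B,p,p',p'')=\chi_{i-1}(B,p).\]
So $\chi_i$ gives the cyclic orientation of every triple of probes in $\pi_i$.

\smallskip
By \eqref{eq:choices} and rigidity, the number of labeled neighborly $d$-polytopes obtained is at least
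\[
\frac12\,N!\,\bigl((N-1)!\bigr)^{t+s}\left(\frac{n^{t(t-1)/2}}{(\log n)^{O(1)}}\right)^{N}
=(n!)^{1+t+s+\frac{t(t-1)}2-o(1)}.
\]
Since $1+t+s=\frac d2-t$, this is the claimed bound.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:om}}]
Let all weights be $1$. The function
\[\Phi(x_0,x_1,\dots,x_t)=\varphi_{(x_1,\dots,x_t)}\bigl(a_0(x_0)\bigr)\]
vanishes at the origin, and by \eqref{eq:nondeg} none of its partial derivatives vanishes there.

Take abstract ordered sets $A_0,\dots,A_t$ of cardinality $\Theta(n)$, together with $u_1,\dots,u_t$, with $n$ elements in total. Call a map $\tau\colon A_0\times\dots\times A_t\to\{-1,1\}$ \Defn{monotone} if, for each $i$, it is weakly monotone in the $i$th argument in the direction given by the sign of $\partial_i\Phi(0)$. Let $\chi_\tau$ be the alternating function that has the signs of Lemma~\ref{lem:curves} on non-transversal sets and is given by $\tau$ on transversal ones, these being listed as in the definition of $\varphi_x$.

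We claim that $\chi_\tau$ is a chirotope. It suffices to verify the three-term Grassmann--Pl\"ucker relations \cite[Theorem~3.6.2]{BLSWZ}, and each of them involves only $r+2$ elements. So it is enough to realize the restriction of $\chi_\tau$ to an arbitrary set $R$ of $r+2$ elements. If $R$ has no transversal subset, any points on the curves will do. Otherwise, $R$ consists of a transversal set and two more elements, and its transversal subsets form an array of format $2\times2$ or $1\times 3$. Every monotone sign pattern on such an array is the sign pattern of the differential of $\Phi$ at the origin, evaluated on suitable increasing parameters. After scaling these parameters towards $0$, it is the sign pattern of $\Phi$ itself. This proves the claim.

By Lemma~\ref{lem:curves}, $\chi_\tau$ is balanced by blocks. Lifting along $A_0,\dots,A_t$, and once more if $d=4t+4$, gives a balanced chirotope of rank $d+1$. By \eqref{eq:contract}, it determines $\tau$ on all tuples that avoid a fixed set of $O(1)$ elements.

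Number each $A_i$ in the direction in which $\tau$ has to increase, and grade the tuples by the sum of their numbers. Some level contains $\Omega(n^t)$ tuples that avoid the fixed set. Any map that is $-1$ below this level, $+1$ above it and arbitrary on it is monotone. This yields $2^{\Omega(n^t)}$ neighborly oriented matroids. By Theorem~\ref{thm:known}(i) and rigidity, only $2^{O(n\log n)}$ neighborly oriented matroids of rank $d+1$ are realizable, and $t\ge2$.
\end{proof}

\end{document}
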